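\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\baselineskip=15.5pt

\title[Affine connections and the fundamental group]{Holomorphic affine connections and linear representations of the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the fundamental group of a compact complex manifold with a holomorphic affine connection has a complex linear representation with infinite image. In particular it is infinite, as conjectured by Dumitrescu and McKay. Two natural strengthenings of this conjecture are shown to fail. There is a compact threefold whose tangent bundle has a holomorphic connection but no flat one, and there is a simply connected compact fivefold with trivial canonical bundle carrying a rigid holomorphic geometric structure of affine type.
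\end{abstract}

\maketitle

\section{Introduction}

The starting point of this article is the following question: {\it can the tangent bundle of a simply connected compact complex manifold $X$ have a holomorphic connection?} Such a connection is called a holomorphic affine connection. Throughout, $X$ is connected and of positive dimension.

For K\"ahler manifolds the answer is no. The connection forces the real Chern classes to vanish \cite{At}, and Yau's theorem then shows that $X$ is covered by a torus \cite{Ya,IKO}. Non-K\"ahler examples are far more varied. They include linear Hopf manifolds, certain elliptic bundles over curves, and compact quotients of complex Lie groups by lattices. Dumitrescu and McKay conjectured that the fundamental group is always infinite, and proved it in algebraic dimension zero \cite{DM}; see \cite{BDM} for Cartan geometries.

Biswas and Dumitrescu \cite{BD1} obtained the same conclusion for holomorphic Riemannian metrics in algebraic dimension one, and for rigid geometric structures of affine type on Calabi--Yau manifolds with polystable tangent bundle. They later treated all holomorphic Riemannian metrics \cite{BD2}. When $K_X$ is trivial, a rigid structure of affine type is known to force an infinite fundamental group if $X$ is a Fujiki manifold, a threefold, or of algebraic dimension at most one \cite{BCDG}, and also if $TX$ is semistable or $h^0(TX)=h^0(T^*X)$ \cite{BD3}.

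Our main result (Theorem \ref{thm:main}) proves the conjecture of Dumitrescu and McKay in a stronger form:

{\it If a compact complex manifold admits a holomorphic affine connection, then its fundamental group has a finite dimensional complex representation with infinite image.}

Nothing is assumed about the algebraic dimension, the canonical bundle or the stability of $TX$. The theorem also holds for connections transverse to a nonsingular holomorphic foliation.

Two more general statements have been proposed in this context. The question motivating \cite{BD1} is whether a holomorphic connection on $TX$ implies the existence of a flat one. This is true for surfaces \cite{IKO}. Theorem \ref{thm:noflat} shows that it fails in all higher dimensions:

{\it For every $n\geq 3$ there is a compact complex $n$-fold with a holomorphic affine connection whose tangent bundle has no flat connection.}

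It was also conjectured that, when $K_X$ is trivial, every rigid holomorphic geometric structure of affine type is locally homogeneous and forces an infinite fundamental group \cite[Conjecture 1.2]{BD2}, \cite{BCDG}. Theorem \ref{thm:rigid} disproves this:

{\it There is a simply connected compact complex fivefold with trivial canonical bundle which carries a rigid holomorphic geometric structure of affine type that is not locally homogeneous.}

Thus polystability can be removed from the result of \cite{BD1} on fundamental groups for connections, but not for arbitrary rigid structures.

The proof of the main theorem is by contradiction. In Section \ref{sec:killing} we pass to a transverse connection of minimal rank and construct its Killing fields. Section \ref{sec:orbifold} contains the results on orbifolds of general type that we need. In Section \ref{sec:main} we show that the Killing fields define a fibration over such an orbifold, and we use Simpson's correspondence to produce a flat bundle on $X$ with infinite monodromy. The two examples are in Section \ref{sec:examples}, which is independent of the rest.

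\section{Transverse connections and Killing fields}\label{sec:killing}

\begin{definition}
A {\it transverse connection} on a complex manifold $X$ is a nonsingular holomorphic foliation $\mathcal N\subset TX$ of positive codimension, together with torsionfree holomorphic affine connections on its local leaf spaces which are preserved by the transition maps.
\end{definition}

The normal bundle $Q=TX/\mathcal N$ then has a holomorphic connection $\nabla$, whose curvature we denote by $R$. A {\it basic tensor} is a global holomorphic section of $Q^{\otimes l}\otimes (Q^*)^{\otimes m}$ which is locally pulled back from the leaf spaces. It is called {\it covariant} if $l=0$ and $m\geq 1$. The curvature is basic. Products, permutations, contractions and covariant derivatives of basic tensors are basic. Local computations will be made on the leaf spaces.

The torsionfree part of a holomorphic affine connection is a transverse connection with $\mathcal N=0$.

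We use two standard facts. A coherent subsheaf of a vector bundle which is preserved by a holomorphic connection is a subbundle. On a compact manifold, the sum of any family of coherent subsheaves of a vector bundle is the sum of finitely many of them.

\begin{lemma}\label{lem:quotient}
Let $\mathcal K\subsetneq Q$ be a subbundle preserved by $\nabla$, such that $R(v,Y)Z\in\mathcal K$ for all $v\in \mathcal K$ and $Y,Z\in Q$. Then $\nabla$ induces a transverse connection with normal bundle $Q/\mathcal K$.
\end{lemma}

\begin{proof}
Since $\nabla$ is torsionfree, $\mathcal K$ is integrable on each local leaf space, and the connection induced on $Q/\mathcal K$ restricts along $\mathcal K$ to the Bott connection. Its curvature vanishes when contracted with $\mathcal K$. So it descends to the local leaf spaces of $\mathcal K$, where it is again torsionfree.
\end{proof}

\subsection{A transverse connection of minimal rank}\label{ss:minimal}

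In the rest of this section, $X$ is a compact complex manifold with a transverse connection, and we assume:
\begin{equation}\label{H}
\text{\it every representation $\pi_1(X)\longrightarrow {\rm GL}(N,\C)$ has finite image.}
\end{equation}
Finite unramified covers inherit \eqref{H}, by induction of representations. A closed holomorphic one-form on $X$ has no periods by \eqref{H}, so it vanishes.

Some finite cover of $X$ has a nonzero covariant basic tensor. Indeed, either the two-form $\tr R$ is nonzero, or $\det Q^*$ is flat and has a nonzero parallel section on a finite cover.

Among all transverse connections on finite unramified covers of $X$ which have a nonzero covariant basic tensor, choose one for which the rank of $Q$ is {\it minimal}. We call the corresponding cover $X$ again. Minimality persists on further finite covers.

\begin{lemma}\label{lem:kernel}
For every $x\in X$ and every nonzero $v\in Q_x$, there is a covariant basic tensor $\tau$ with $\tau(v,\cdot,\ldots,\cdot)\neq 0$.
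\end{lemma}

\begin{proof}
The local one-forms $\tau(\cdot,Y_2,\ldots,Y_m)$, for all covariant basic $\tau$, generate a nonzero coherent subsheaf of $Q^*$. It is preserved by $\nabla$, since $\nabla\tau$ is again covariant and basic. So its annihilator is a subbundle $\mathcal K\subsetneq Q$ preserved by $\nabla$. We must show that $\mathcal K=0$.

For each covariant basic $\tau$, the tensor $\tau(R(\cdot,\cdot)\,\cdot\,,\cdot,\ldots,\cdot)$ is covariant and basic, so it is annihilated by $\mathcal K$. Hence $R(v,Y)Z\in \mathcal K$ for $v\in\mathcal K$, and Lemma \ref{lem:quotient} applies. Each $\tau$ is a tensor of $Q/\mathcal K$ and satisfies $\nabla_v\tau=0$ for $v\in \mathcal K$. It is therefore basic for the new foliation. Minimality gives $\mathcal K=0$.
\end{proof}

\subsection{Killing fields}

We now construct the infinitesimal symmetries of all basic tensors at once. This combines Nomizu's extension method \cite{No} with the device, used in \cite{BD1}, of including the vector fields in the structure so that its symmetries commute.

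An endomorphism $\Phi$ of $Q$ acts on tensors as a derivation $\tau\mapsto\Phi\cdot\tau$. For $(v,\Phi)\in Q\oplus\End Q$, put
$$
\ell_\tau(v,\Phi)\,=\,\nabla_v\tau-\Phi\cdot\tau .
$$
The Lie derivative of $\tau$ along a basic section $a$ of $Q$ is $\ell_\tau(a,\nabla a)$.

\begin{proposition}\label{prop:killing}
After replacing $X$ by a finite unramified cover, there is a finite dimensional space $\fa$ of basic sections of $Q$ with the following properties.
\begin{enumerate}
\item The elements of $\fa$ preserve all basic tensors; in particular they commute. They also preserve $\nabla$, that is, $\nabla_Y(\nabla a)=R(Y,a)$ for $a\in\fa$.
\item If $(v,\Phi)\in Q_x\oplus\End Q_x$ is annihilated by $\ell_\tau$ for every basic $\tau$, then $(v,\Phi)=(a(x),\nabla a(x))$ for some $a\in\fa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider on $Q\oplus\End Q$ the connection given on leaf spaces by
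$$
D_Y(v,\Phi)\,=\,(\nabla_Yv-\Phi Y,\ \nabla_Y\Phi-R(Y,v)).
$$
For a local section $w$, the Ricci identity gives
$$
\nabla_Y(\ell_\tau(w))\,=\,\ell_{\nabla\tau}(w)(Y)+\ell_\tau(D_Yw).
$$
So the components of all the $\ell_\tau$ generate a $D$-invariant subsheaf of the dual bundle, and their common kernel $\mathcal G$ is a $D$-invariant subbundle. By the two Bianchi identities, the curvature of $D$ evaluated on $(Y,Z)$ sends $w$ to $(0,\ell_R(w)(Y,Z))$. Thus $\mathcal G$ is flat.

The bundle $\mathcal G$ of a finite cover is contained in the pullback of that of $X$. Pass to a cover where its rank is least, and then, using \eqref{H}, to a cover where its monodromy is trivial. The flat sections of $\mathcal G$ have the form $(a,\nabla a)$, and these $a$ form the required space.
\end{proof}

\section{Orbifolds of general type and vanishing results}\label{sec:orbifold}

Let $S$ be a projective manifold of dimension $d\geq1$. Let $\Delta=\sum_D(1-1/m_D)D$ have simple normal crossing support, where the $m_D$ are positive integers. The pair $(S,\Delta)$ is an orbifold. At a general point of a prime divisor $D$, its chart is
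\begin{equation}\label{chart}
(z_1,z_2,\ldots,z_d)\,\longmapsto\,(z_1^{m_D},z_2,\ldots,z_d).
\end{equation}
A rational tensor on $S$ is {\it $\Delta$-regular along $D$} if its pullback by \eqref{chart} is holomorphic. An {\it adapted cover} is a finite Galois cover $g:\Sigma\to S$, with $\Sigma$ smooth, whose ramification order over each $D$ is divisible by $m_D$. Such covers exist \cite[Theorem 1-1-1]{KMM}. Let $\mathcal T$ be the pullback to $\Sigma$ of the orbifold tangent bundle.

\begin{theorem}[{Campana--P\u aun \cite[Theorem 7.11]{CP}}]\label{thm:CP}
If there are a big line bundle $L$ on $S$ and a nonzero morphism $g^*L\to(\mathcal T^*)^{\otimes m}$ with $m\geq1$, then $K_S+\Delta$ is big.
\end{theorem}

Assume now that $K_S+\Delta$ is big. By \cite{BCHM} the pair has a canonical model $(S_c,\Delta_c)$, which is klt with $K_{S_c}+\Delta_c$ ample. Assume also that the birational map $\rho:S\to S_c$ is a morphism. Then $\Delta_c=\rho_*\Delta$ and
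$$
K_S+\Delta\,=\,P+E,\qquad P=\rho^*(K_{S_c}+\Delta_c),
$$
where $E$ is effective and exceptional. Here and below, {\it exceptional} means contracted by $\rho$. Exceptional divisors have degree zero with respect to $P^{d-1}$.

Guenancia and Taji proved that the orbifold tangent sheaf of a projective log canonical pair with nef and big log canonical divisor is semistable with respect to that divisor \cite[Theorem C]{GT}. Applied to $(S_c,\Delta_c)$, this gives:

\begin{theorem}[\cite{GT}]\label{thm:GT}
The bundle $\mathcal T$ is semistable, of negative slope, with respect to $(g^*P)^{d-1}$.
\end{theorem}

The proof of the second part of the next lemma adapts the approximation method of Enoki \cite{En} and Guenancia \cite{Gu}.

\begin{lemma}\label{lem:vanishing}
Let $e$ be a rational tensor on $S$ which is $\Delta$-regular along every non-exceptional prime divisor.
\begin{enumerate}
\item If $e$ is a vector field, then $e=0$.
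\item If $e$ is an endomorphism of $TS$ with $e^2=0$, then $e=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero vector field would generate a saturated rank one subsheaf of $\mathcal T$ of nonnegative degree. So (1) follows from Theorem \ref{thm:GT}.

For (2), we show that $e$ is parallel for a K\"ahler--Einstein metric on a Zariski open set. Smoothness is meant in the orbifold sense. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$ and normalize curvature forms to represent Chern classes.

Let $\omega_0\geq0$ be a smooth form representing $P$. Write $P\sim_{\mathbb Q}A+N$ with $A$ ample and $N$ effective, and choose an orbifold K\"ahler form $\theta$ representing $A$. Outside $N$ we have $\theta=\omega_0+dd^c\psi$, where $\psi\leq 0$ is smooth and tends to $-\infty$ along $N$. Write $E=c\,{\rm div}(s)$, where $c>0$ and $s$ is a section of a Hermitian line bundle of curvature $\Theta$. Choose a volume form $dV$ with $-\Ric(dV)=\omega_0+c\,\Theta$.

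For $t,\varepsilon\in(0,1]$, the Aubin--Yau theorem \cite{Ya}, in its orbifold form, gives a K\"ahler metric
$$
\omega=\omega_0+t\theta+dd^c\varphi\qquad\text{with}\qquad \omega^d=\exp(\varphi)\,(|s|^2+\varepsilon)^c\,dV .
$$
Below, $C$ denotes constants independent of $t$ and $\varepsilon$. With $\chi_\varepsilon=\varepsilon/(|s|^2+\varepsilon)$, we have
\begin{equation}\label{ricci}
\Ric\omega=-\omega+t\theta-\Theta_\varepsilon,\qquad
\Theta_\varepsilon:=c\big(\Theta+dd^c\log(|s|^2+\varepsilon)\big)\geq -C_0\chi_\varepsilon\theta .
\end{equation}

We first recall the usual estimates. The integral $\int\exp(\varphi)|s|^{2c}dV$ is bounded. So is $\int(\sup\varphi-\varphi)dV$, since $dd^c\varphi\geq -C\theta$. Jensen's inequality then gives $\varphi\leq C$. At a minimum point of $\varphi-\psi$ we have $\omega\geq\theta$, whence $\varphi-\psi\geq -C$ everywhere. Since $\Ric\omega\leq C\theta$, the Aubin--Yau inequality gives
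$$
\tr_\omega dd^c\log\tr_\theta\omega\,\geq\,-C_1\tr_\omega\theta .
$$
Moreover $\tr_\omega dd^c(\varphi-\psi)\leq d-\tr_\omega\theta$. The maximum principle applied to $\log\tr_\theta\omega-(C_1+1)(\varphi-\psi)$ now yields $\omega\leq C\exp(-C\psi)\theta$. For fixed $t$, the same argument with $\varphi$ in place of $\varphi-\psi$, using $\tr_\omega dd^c\varphi\leq d-t\tr_\omega\theta$, yields $\omega\leq C_t\theta$ with $C_t$ independent of $\varepsilon$.

By the last bound, $\int\chi_\varepsilon\theta\wedge\omega^{d-1}\to0$ as $\varepsilon\to 0$ with $t$ fixed. Choose a sequence $(t,\varepsilon)\to(0,0)$ along which this integral tends to zero. By the uniform bounds and the Evans--Krylov and Schauder estimates, a subsequence of the metrics converges smoothly on compact subsets of a dense Zariski open set $U$. The limit is a K\"ahler metric $\omega_\infty$ with $\Ric\omega_\infty=-\omega_\infty$. By \eqref{ricci}, $\Ric\omega+\omega=\alpha-\beta$, where the forms
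$$
\alpha=t\theta+C_0\chi_\varepsilon\theta,\qquad \beta=\Theta_\varepsilon+C_0\chi_\varepsilon\theta
$$
are semipositive. Since $E\cdot P^{d-1}=0$, we have $\int(\alpha+\beta)\wedge\omega^{d-1}\to0$ along the sequence.

There is an effective exceptional divisor $G={\rm div}(s')$ such that $\sigma=e\otimes s'$ is holomorphic on the orbifold. We remove $G$ from $U$. Divide a fixed metric on $\cO(G)$ by $|s'|^2+\delta$. As in \eqref{ricci}, the resulting curvature is at least $-C\chi'_\delta\theta$, where $\chi'_\delta=\delta/(|s'|^2+\delta)$. The mean curvature of the endomorphism bundle is the commutator with the Ricci endomorphism, so its norm is at most $C\tr_\omega(\alpha+\beta)$. Integrating the Bochner inequality for $\log(1+|\sigma|^2)$, we get
$$
\int\frac{|D\sigma|^2\,\omega^d}{(1+|\sigma|^2)^2}\,\leq\,
C\int(\alpha+\beta+\chi'_\delta\theta)\wedge\omega^{d-1}+C\,G\cdot(P+tA)^{d-1},
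$$
where $D$ is the Chern connection. Let $\delta\to0$, and then let $(t,\varepsilon)\to(0,0)$ along the sequence. The right side tends to zero. By Fatou's lemma, $e$ is parallel for $\omega_\infty$ on $U$.

Therefore $e$ commutes with the curvature $R^\infty$ of $\omega_\infty$. The K\"ahler symmetry $R^\infty(y,\overline w)z=R^\infty(z,\overline w)y$ then gives $R^\infty(ey,\overline w)=e\circ R^\infty(y,\overline w)$. This endomorphism has square zero, so its trace $\Ric(ey,\overline w)$ vanishes for all $y,w$. As $\Ric\omega_\infty=-\omega_\infty$, we conclude that $e=0$.
\end{proof}

We shall also use the following form of Simpson's correspondence.

\begin{theorem}[{\cite[Theorem 1 and Proposition 3.4]{Si1}, \cite[Section 1]{Si2}}]\label{thm:simpson}
Let $(\mathcal H,\vartheta)$ be a stable Higgs bundle on a polarized projective manifold, with $c_2(\End\mathcal H)=0$ in real cohomology. Then its Hermitian--Yang--Mills metric determines a flat connection on the $C^\infty$ bundle $\End\mathcal H$, functorially for isomorphisms of the data. If the monodromy is finite, the Higgs field ${\rm ad}\,\vartheta$ of $\End\mathcal H$ is zero.
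\end{theorem}

\section{Algebraic reduction and affine connections}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $X$ be a compact complex manifold admitting a holomorphic affine connection or, more generally, a transverse connection. Then $\pi_1(X)$ has a finite dimensional complex representation with infinite image.
\end{theorem}

Assume, by contradiction, that \eqref{H} holds. We take $(X,\mathcal N,Q,\nabla)$ minimal as in Section \ref{ss:minimal}, and $\fa$ as in Proposition \ref{prop:killing}. Let $V\subset Q$ be the saturation of the subsheaf generated by $\fa$, and let $F\subset TX$ be its inverse image.

\subsection{The fibration defined by basic tensors}

The first lemma is a variant of the results of Gromov \cite{Gr} and Dumitrescu \cite{Du} on orbits of Killing fields. We need the invariants to be ratios of holomorphic tensors.

\begin{lemma}\label{lem:fibration}
There is a dominant meromorphic map $f:X\dashrightarrow S$ to a projective manifold of some dimension $d\geq0$, with irreducible general fibers, such that $\ker df=F$ generically. Moreover, there are algebraically independent $u_1,\ldots,u_d\in\C(S)$ and a nonzero basic tensor $\tau$ such that all $(u_i\circ f)\tau$ are holomorphic.
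\end{lemma}

\begin{proof}
Let $k$ be the set of meromorphic functions $u$ on $X$ such that $u\tau$ is a basic tensor for some nonzero basic $\tau$. Taking tensor products, we see that $k$ is a field and that finitely many of its elements have a common $\tau$. Since $\fa$ preserves basic tensors, $du$ vanishes on $F$ for all $u\in k$. We claim that $F$ is generically the common kernel of these differentials.

Choose basic tensors $\tau_1,\ldots,\tau_r$ such that the common kernel of the $\ell_{\tau_j}$ is the bundle $\mathcal G$ in the proof of Proposition \ref{prop:killing}. They define a ${\rm GL}(q,\C)$-equivariant map $\Psi$ from the frame bundle of $Q$ to a sum of tensor representations, where $q={\rm rank}\,Q$. Let $Z$ be the Zariski closure of its image, which is irreducible.

Let $u$ be an invariant rational function on $Z$. The ideal $\{h\in\C[Z] \mid uh\in\C[Z]\}$ contains a nonzero finite dimensional subrepresentation $M$. The maps $h\mapsto h$ and $h\mapsto uh$ define two nonzero equivariant morphisms $Z\to M^*$ with ratio $u$. Since $M^*$ embeds in a sum of tensor representations, $u\circ\Psi\in k$.

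By Rosenlicht's theorem \cite{Ro}, at a general point of $Z$ the differentials of the invariant functions cut out the tangent space of the orbit. So if $x$ is general and $v\in Q_x$ annihilates $k$, there is $\Phi\in\End Q_x$ with $\nabla_v\tau_j=\Phi\cdot\tau_j$ for all $j$. Proposition \ref{prop:killing}(2) gives $v\in V_x$, proving the claim.

The field of meromorphic functions of $X$ is finitely generated. We take for $S$ a smooth projective model of the algebraic closure of $k$ in it.
\end{proof}

A meromorphic function whose differential vanishes on $F$ comes from $S$. Using the frame $du_1,\ldots,du_d$, it follows that every meromorphic tensor of $Q/V$ which is invariant under $\mathcal N$ and $\fa$ comes from a rational tensor on $S$.

We now use Campana's orbifold base \cite{Ca}. By flattening \cite{Hi} and resolution, we may assume that the graph $\Gamma\subset X\times S$ of $f$ is flat over $S$. This persists on higher birational models of $S$. Each prime divisor $D'$ of the normalization $\overline\Gamma$ then maps onto $S$ or onto a prime divisor $D$. In the second case, at a general point of $D'$ we can write
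\begin{equation}\label{local}
f(z_1,\ldots,z_n)=(z_1^{\mu},z_2,\ldots,z_d),
\end{equation}
and we call $\mu$ the multiplicity of $D'$. The prime divisors of $X$ are among those of $\overline\Gamma$. Let $m_D$ be the least multiplicity of a divisor of $\overline\Gamma$ over $D$, and put $\Delta=\sum(1-1/m_D)D$. On every higher model, $\Delta$ lies over the closed set where the fibers of $\Gamma$ are not reduced. So any model is dominated by one on which, in addition, $\Delta$ has simple normal crossing support. We only use such models.

If $\eta$ is a rational covariant tensor on $S$ and $f^*\eta$ is holomorphic on $X$, then $f^*\eta$ is holomorphic on the smooth locus of $\overline\Gamma$. By \eqref{local}, $\eta$ is then $\Delta$-regular along every prime divisor.

\begin{lemma}\label{lem:oneform}
Every basic one-form vanishes, and $d\geq1$.
\end{lemma}

\begin{proof}
Let $\omega\neq0$ be a basic one-form. By \eqref{H}, $d\omega\neq0$. The functions $\omega(a)$, $a\in\fa$, are constant. If they all vanish, then $\omega=f^*\eta$ for a $\Delta$-regular one-form $\eta$. Its poles have order less than one, so $\eta$ is holomorphic on $S$. Hence it is closed, a contradiction.

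So $\omega(a)=1$ for some $a\in\fa$. On a local leaf space $M$, the field $a$ has no zero and preserves $\nabla$ and $\omega$. Given vector fields $Y,Z$ on the local quotient of $M$ by $a$, lift them to sections $\widetilde Y,\widetilde Z$ of $\ker\omega$ and project $\nabla_{\widetilde Y}\widetilde Z$. This defines a transverse connection with normal bundle $Q/\cO_Xa$. The nonzero form $d\omega$ is basic for it, because $i_ad\omega=L_a\omega=0$. This contradicts minimality.

If $d=0$, then $\fa$ generically spans $Q$. Contracting a nonzero covariant basic tensor with suitable elements of $\fa$ then gives a nonzero basic one-form, which is impossible.
\end{proof}

\begin{lemma}\label{lem:big}
There is a nonzero covariant basic tensor of the form $f^*\eta$, and $K_S+\Delta$ is big.
\end{lemma}

\begin{proof}
Take $\tau$ and $u_i$ as in Lemma \ref{lem:fibration}. By Lemma \ref{lem:kernel}, contraction with covariant basic tensors embeds $Q$ in a sum of tensor powers of $Q^*$. Applying this to each contravariant index of $\tau$ and choosing a nonzero component, we may assume that $\tau$ is a section of $(Q^*)^{\otimes m}$. Next contract $\tau$ with elements of $\fa$, in any position, as long as the result is nonzero. These operations keep the tensors $(u_i\circ f)\tau$ holomorphic.

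At the end, $\tau$ is annihilated by $V$ in every position, so $\tau=f^*\eta$. Its degree $m$ is positive, since $u_1\circ f$ is not holomorphic. The tensors $\eta$ and $u_i\eta$ are $\Delta$-regular along all divisors. Let $H$ be the maximum of the polar divisors of the $u_i$. Then $H$ is big, and $\eta$ defines a nonzero morphism $g^*\cO_S(H)\to(\mathcal T^*)^{\otimes m}$. Theorem \ref{thm:CP} applies.
\end{proof}

Consider a rational $m$-canonical form on $S$, with $m$ sufficiently divisible, and let $j$ be its pole order along $D$. Its pullback by \eqref{local} is holomorphic exactly when $j\leq m(1-1/\mu)$. Hence, by Hartogs' theorem,
\begin{equation}\label{ring}
H^0(S,m(K_S+\Delta))=\{\text{rational $m$-canonical forms }\eta \mid f^*\eta\text{ is holomorphic on }X\}.
\end{equation}
So the canonical model $S_c$ does not depend on our model $S$. We may therefore assume that $\rho:S\to S_c$ is a morphism, as in Section \ref{sec:orbifold}.

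\begin{lemma}\label{lem:divisor}
Over every non-exceptional prime divisor $D\subset S$ there is a prime divisor of $X$ itself with multiplicity $m_D$.
\end{lemma}

\begin{proof}
Otherwise, every divisor of $X$ over $D$ has multiplicity at least $m_D+1$. For $m$ large and divisible, every section of $m(K_S+\Delta)+D$ then has holomorphic pullback to $X$. By \eqref{ring},
$$
h^0(mP+D)\,\leq\, h^0(m(K_S+\Delta)+D)\,=\,h^0(m(K_S+\Delta))\,=\,h^0(mP).
$$
But $\rho_*\cO_S(D)$ strictly contains $\cO_{S_c}$, and $K_{S_c}+\Delta_c$ is ample. So $h^0(mP+D)>h^0(mP)$ for such $m$, a contradiction.
\end{proof}

At a general point of this divisor of $X$, the map $f$ is a submersion onto the orbifold chart \eqref{chart}, with kernel $F$. Consequently, if a basic tensor induces a tensor of $Q/V$, the corresponding rational tensor on $S$ is $\Delta$-regular along all non-exceptional divisors. Lemma \ref{lem:vanishing} can therefore be applied to it.

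\subsection{The structure of the Killing algebra}

\begin{proposition}\label{prop:structure}
There is a decomposition $Q=Q_1\oplus\cdots\oplus Q_r$, with nonzero basic projections $p_i$, such that $\fa=\bigoplus p_i\fa$. Each $p_i\fa$ is either zero or spanned by a nowhere vanishing section $\xi_i$ with $\nabla\xi_i=p_i$. In particular, $V$ is a subbundle of $Q$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:vanishing}(1), every basic section of $Q$ lies in $V$. Hence the finite dimensional algebra $\mathcal R$ of basic endomorphisms of $Q$ preserves $V$. By Lemma \ref{lem:vanishing}(2), its image $\overline{\mathcal R}$ in $\End(Q/V)$ has no nonzero nilpotent element. So $\overline{\mathcal R}\cong\C^r$, and its minimal idempotents give a decomposition $Q/V=T_1\oplus\cdots\oplus T_r$.

Let $X_1$ be the open set on which $V$ is a subbundle. Its complement has codimension at least two. For a local section $v$ of $V$, the map $TX\to Q/V$ induced by $\nabla v$ depends $\cO_X$-linearly on $v$. For $a\in\fa$ we have $\nabla a\in\mathcal R$, and $\fa$ generically spans $V$. So $\nabla v$ induces an endomorphism of $Q/V$ which acts on each $T_i$ by a scalar $\lambda_i(v)$. This defines holomorphic homomorphisms
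$$
\lambda_i\,:\,V|_{X_1}\longrightarrow\cO_{X_1},
$$
and the functions $\lambda_i(a)$, $a\in\fa$, are constant. Let $\fa_0\subset\fa$ be the common kernel of the $\lambda_i$, and let $V_0$ be the saturated subsheaf it generates. Then $V_0=\bigcap\ker\lambda_i$ on $X_1$.

For $a\in\fa_0$, the endomorphism $\nabla a$ maps $Q$ into $V$. The one-forms $\lambda_i\circ\nabla a$ extend to basic one-forms on $X$, so they vanish by Lemma \ref{lem:oneform}. Thus $\nabla a$ maps $Q$ into $V_0$. It follows that $V_0$ is preserved by $\nabla$, hence is a subbundle, and that $R(Y,a)=\nabla_Y(\nabla a)$ also takes values in $V_0$. By Lemma \ref{lem:quotient}, $Q/V_0$ is the normal bundle of a transverse connection. The tensor $f^*\eta$ of Lemma \ref{lem:big} is basic for it. By minimality, $V_0=0$.

So $(\lambda_1,\ldots,\lambda_r)$ is injective on $\fa$. It provides a left inverse of $\fa\otimes\cO\to V$ on $X_1$, and this map is therefore an isomorphism there. There are two consequences. First, every basic section of $Q$ belongs to $\fa$, since its coefficients are holomorphic on $X_1$ and hence constant. Second, the components of a basic endomorphism $Q\to V$ are basic one-forms, so $\mathcal R=\overline{\mathcal R}$.

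Let $p_i$ be the minimal idempotents of $\mathcal R$, and put $Q_i=p_iQ$. Then $\fa=\bigoplus p_i\fa$, and $\nabla a=\sum_j\lambda_j(a)p_j$ for $a\in\fa$. For $j\neq i$, the basic one-form
$$
v\,\longmapsto\,\tr\big(Y\mapsto p_j(\nabla_Yp_i)v\big)
$$
takes the value $\lambda_j(a)\,{\rm rank}\,Q_j$ on $a\in p_i\fa$. It vanishes by Lemma \ref{lem:oneform}. Hence $\lambda_i$ is injective on $p_i\fa$, and this space is zero or is spanned by a section $\xi_i$ with $\nabla\xi_i=p_i$.

Suppose that $\xi_i(x)=0$. For every covariant basic $\tau$, the equation $\ell_\tau(\xi_i,p_i)=0$ gives $p_i\cdot\tau(x)=0$. The derivation $p_i$ acts by $-l$ on the summands of $(Q_x^*)^{\otimes m}$ having exactly $l$ factors $Q_{i,x}^*$. So every $\tau(x)$ is annihilated by $Q_{i,x}$, contrary to Lemma \ref{lem:kernel}.
\end{proof}

\subsection{The leaf space}

By Proposition \ref{prop:structure}, $F$ is a nonsingular foliation.

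\begin{lemma}\label{lem:leaves}
The leaves of $F$ are compact with finite holonomy. The leaf space is a compact complex orbifold $\mathcal S$, and there is a bimeromorphic morphism $S\to|\mathcal S|$ to its underlying space, compatible with $f$. The bundles $Q_i$ and the sections $\xi_i$ descend to $\mathcal S$, and $T\mathcal S=\bigoplus T_i$. On $\mathcal S$, each $\End Q_i$ has a holomorphic connection, and so does $Q_i$ if $p_i\fa=0$.
\end{lemma}

\begin{proof}
A general fiber $\Gamma_s\subset X$ of the graph is a compact leaf. Since $\Gamma\to S$ is flat, every fiber is a limit of general ones, so it is a union of leaves. It is also a connected compact analytic set of dimension ${\rm rank}\,F$, so it is a single leaf. These fibers cover $X$. As cycles they vary continuously over the compact manifold $S$, so their volumes are bounded.

By Epstein's theorem \cite{Ep}, a foliation with compact leaves of bounded volume has finite holonomy groups and a Hausdorff leaf space. The transversals, modulo holonomy, are then the charts of an orbifold $\mathcal S$. The map $s\mapsto\Gamma_s$ from $S$ to $|\mathcal S|$ has analytic graph, so it is holomorphic. Its meromorphic inverse is induced by $f$.

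Call a local section of $Q$ {\it invariant} if it comes from a local leaf space of $\mathcal N$ and commutes with $\fa$. This defines a flat partial connection along $F$ for which all basic tensors are parallel. Consider a loop in a leaf, based at $x$, along which the holonomy of $F$ is trivial. Its monodromy on $Q_x$ is the identity on $V_x$ and on $Q_x/V_x$, so it equals ${\rm Id}+\Phi$ with $\Phi^2=0$. All its powers fix $\tau(x)$ for every basic $\tau$, whence $\Phi\cdot\tau(x)=0$. By Proposition \ref{prop:killing}(2), $(0,\Phi)=(a(x),\nabla a(x))$ for some $a\in\fa$. Proposition \ref{prop:structure} forces $a=0$, so $\Phi=0$. Therefore $Q$ descends to $\mathcal S$, together with the $p_i$ and $\xi_i$.

The connection $p_i\nabla$ on $Q_i$ is preserved by $\fa$. If $Y$ is an invariant section of $Q_i$ and $a\in\fa$, then $\nabla_aY=\nabla_Ya=\lambda_i(a)Y$. So the induced connection on $\End Q_i$ agrees along $F$ with the partial connection, and it descends. If $p_i\fa=0$, then $\lambda_i=0$ and the same holds for $Q_i$.
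\end{proof}

The last step uses the Higgs bundle by which Simpson uniformizes ball quotients \cite{Si1}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing to a higher model, choose a simple normal crossing divisor $D_0\subset S$ containing the support of $\Delta$, such that $S\setminus D_0$ maps isomorphically onto an open subset of $|\mathcal S|$ with trivial isotropy. By \cite[Theorem 1-1-1]{KMM}, there is an adapted cover $g:\Sigma\to S$ whose ramification orders over $D_0$ are divisible by the orders of all isotropy groups of $\mathcal S$.

The map $\Sigma\to|\mathcal S|$ lifts locally to the orbifold charts. Indeed, for a small ball $U\subset\Sigma$, the group $\pi_1(U\setminus g^{-1}D_0)$ is normally generated by meridians, and these map trivially to the local isotropy group. So a lift exists outside $g^{-1}D_0$, and it extends by Riemann's theorem. Two lifts differ by a unique change of chart. Thus vector bundles on $\mathcal S$, and their connections, pull back to Galois equivariant ones on $\Sigma$. We keep the same notation for these pullbacks.

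By Lemma \ref{lem:divisor}, the chart of $(S,\Delta)$ at a general point of a non-exceptional divisor is a transversal of $F$. So on $\Sigma$ the bundles $T\mathcal S$ and $\mathcal T$ agree along all divisors of positive degree with respect to $(g^*P)^{d-1}$. By Theorem \ref{thm:GT}, the direct summand $T_1$ is semistable of negative slope for this class.

A bundle with a holomorphic connection on a projective manifold has vanishing real Chern classes \cite[Theorem 4]{At}. If $p_1\fa=0$, then $T_1=Q_1$ would have degree zero by Lemma \ref{lem:leaves}. So $p_1\fa\neq0$, and there is an exact sequence
$$
0\longrightarrow\cO\stackrel{\xi_1}{\longrightarrow}Q_1\longrightarrow T_1\longrightarrow0 .
$$
Put $\mathcal H=\cO\oplus T_1$. On $\Sigma$ we have $c_2(\End\mathcal H)=c_2(\End Q_1)=0$, again by Lemma \ref{lem:leaves}. Define a Higgs field $\vartheta$ on $\mathcal H$ by declaring that $\vartheta(T_1)=0$ and that $\vartheta(1)\in H^0(\Sigma,T_1\otimes\Omega^1_\Sigma)$ is the generically surjective map $T\Sigma\to T\mathcal S\to T_1$. Clearly $\vartheta\wedge\vartheta=0$.

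A $\vartheta$-invariant subsheaf which is not contained in $T_1$ has full rank. A nonzero subsheaf $\mathcal E\subset T_1$ satisfies
$$
\mu(\mathcal E)\,\leq\,\mu(T_1)\,<\,\mu(\mathcal H)
$$
with respect to $(g^*P)^{d-1}$. Let $A$ be ample on $S$. Since $T_1$ embeds in a direct sum of copies of a line bundle, the slopes of its subsheaves with respect to each $(g^*P)^j(g^*A)^{d-1-j}$ are bounded above. Hence $(\mathcal H,\vartheta)$ is stable for the ample class $g^*(P+\varepsilon A)$, for small rational $\varepsilon>0$. Theorem \ref{thm:simpson} gives a Galois invariant flat connection on $\End\mathcal H$ over $\Sigma$. Its monodromy is infinite, since ${\rm ad}\,\vartheta\neq0$.

Let $S^\circ$ be the complement in $S$ of $D_0$ and of the branch divisor of $g$. The flat connection descends to $S^\circ$, where its monodromy is still infinite. View $S^\circ$ as a Zariski open subset of $|\mathcal S|$, and let $X^\circ$ be its inverse image in $X$. The map $X^\circ\to S^\circ$ is a proper submersion with connected fibers, so it is surjective on fundamental groups. We obtain a representation of $\pi_1(X^\circ)$ with infinite image.

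It remains to see that this representation kills the meridian of each divisorial component of $X\setminus X^\circ$. Such a component is a union of leaves, so its image in the normal space $|\mathcal S|$ is a divisor. Over a general point of this divisor, $S\to|\mathcal S|$ is an isomorphism. Let $U_0$ be a transversal of $F$ at a general point of the component, and let $y\in\Sigma$ lie over the same point of $|\mathcal S|$. In suitable coordinates, a local lift $(\Sigma,y)\to U_0$ is $(t,z)\mapsto(t^l,z)$.

The deck group of this lift is a subgroup of the Galois group, so it preserves the flat connection. It acts trivially on the fiber of $\End\mathcal H$ at $y$, because this bundle is pulled back from $U_0$. Hence it fixes every flat section near $y$. These sections descend to a flat frame on the complement of the divisor in $U_0$. So the monodromy of the meridian is trivial.

The representation therefore factors through $\pi_1(X)$. This contradicts \eqref{H}.
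\end{proof}

\subsection{An application to Calabi--Yau manifolds}

As in \cite{BD1}, a compact complex manifold is called Calabi--Yau if its first Bott--Chern class vanishes.

\begin{corollary}
If a compact Calabi--Yau manifold $X$ admits a holomorphic projective connection, then $\pi_1(X)$ has a finite dimensional complex representation with infinite image.
\end{corollary}

\begin{proof}
The bundle $K_X$ has a flat Hermitian metric. Under \eqref{H}, it becomes trivial on a finite cover. There the projective connection is represented by a holomorphic affine connection (see \cite{BD1,BCDG}), contrary to Theorem \ref{thm:main}.
\end{proof}

\section{Torus fibrations and counterexamples}\label{sec:examples}

\subsection{A tangent bundle with no flat connection}

\begin{theorem}\label{thm:noflat}
For every $n\geq3$ there is a compact complex manifold $X$ of dimension $n$ with a holomorphic affine connection and with $c_1(X)\neq0$ in $H^2(X,\R)$. In particular, the complex vector bundle $TX$ has no flat connection.
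\end{theorem}

\begin{proof}
Taking products with tori, it is enough to treat $n=3$. Let $E=\C/\Z[\sqrt{-1}]\cong\C^*/e^{2\pi\Z}$. Let $\nu:C\to E$ be a double cover branched at two points, so that $C$ has genus two. Put $B=C\times E$, and let $h\in H^2(B,\Z)$ be the pullback of the class of a point of $C$. A principal $E$-bundle on $B$ has a Chern class in $H^2(B,\Z[\sqrt{-1}])\subset H^2(B,\C)$, represented up to sign by the curvature of any principal connection. We combine two such bundles.

Let $K_C^\times$ be the complement of the zero section in $K_C$, and put
$$
X_1\,=\,(K_C^\times/e^{2\pi\Z})\times E\,\longrightarrow\, B .
$$
Its Chern class is $2h$. The map $(z_1,z_2)\mapsto z_2^2\,d(z_1/z_2)$ identifies $\{{\rm Im}(z_1/z_2)>0\}/\{\pm1\}$ with the space of nonzero cotangent vectors of the upper half-plane, equivariantly for ${\rm PSL}(2,\R)$. So $K_C^\times$ has a $\C^*$-invariant affine structure, and $X_1$ has an $E$-invariant holomorphic affine connection.

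The Iwasawa manifold is the quotient of the complex Heisenberg group by its $\Z[\sqrt{-1}]$-points. It is a principal $E$-bundle over $E\times E$ with a holomorphic principal connection of curvature $\pm dz\wedge dw$. Let $X_2\to B$ be its pullback by $\nu\times{\rm Id}$. The Chern class $\sigma$ of $X_2$ is nonzero and of type $(2,0)$.

Let $\pi:X\to B$ be the sum of these principal bundles, that is, the quotient of $X_1\times_BX_2$ by the antidiagonal action of $E$. Atiyah classes add, and that of $X_2$ is zero. So the bundles $TX/E$ and $TX_1/E$ on $B$ are isomorphic, compatibly with their projections to $TB$. Denote this common bundle and projection by $j:\mathcal A\to TB$. On either total space, an $E$-invariant holomorphic affine connection is the same as a $\C$-linear sheaf map $D:\mathcal A\to\mathcal A^*\otimes\mathcal A$ satisfying
$$
D(us)\,=\,j^*du\otimes s+uDs\qquad (u\in\cO_B).
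$$
Since $X_1$ has such a connection, so does $X$.

The Chern class of $\pi$ is $2h+\sigma$. By the Leray spectral sequence, the kernel of $\pi^*$ on $H^2(B,\R)$ is spanned by $2h+{\rm Re}\,\sigma$ and ${\rm Im}\,\sigma$. Every nontrivial real combination of these two classes has a nonzero $(2,0)$-part, so $h$ is not in the kernel. Therefore $c_1(X)=\pi^*c_1(B)=-2\pi^*h\neq0$.
\end{proof}

\subsection{A rigid structure on a simply connected manifold}

A holomorphic geometric structure of affine type and order $k$ is an equivariant holomorphic map from the bundle of $k$-frames to an affine variety. A finite family of sections of vector bundles associated to algebraic representations of the group of $k$-jets is an example. The structure is {\it rigid} if, for some $l$, its isometric jets of order $l+1$ are determined by the underlying jets of order $l$ \cite{Gr}.

By \cite[Theorem 5.1]{BCDG}, a simply connected compact manifold with trivial canonical bundle and such a rigid structure must be a non-isotrivial torus fibration. We construct one from the twistor family of a torus, which goes back to Blanchard \cite{Bl}. Pulling back a twistor family so as to trivialize the canonical bundle is also the idea behind the Calabi--Gray manifolds, on which holomorphic tensors can have zeros (see the discussion in \cite{BD3}).

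\begin{theorem}\label{thm:rigid}
There is a simply connected compact complex manifold $X$ of dimension five, with $K_X$ trivial, which carries a rigid holomorphic geometric structure of affine type that is not locally homogeneous.
\end{theorem}

\begin{proof}
Consider the three-dimensional subspaces $W\subset\C^6$ which are isotropic for $\sum z_i^2$. One of their two families is parametrized by $Z\cong\C\mathbb P^3$. The quotient bundle $\mathcal U=\C^6/W$ satisfies $TZ=\bigwedge^2\mathcal U$, so $\det\mathcal U=\cO(2)$. Since $W\cap\R^6=0$, the group $\Z^6$ is a lattice in every fiber of $\mathcal U$.

Let $B\subset Z$ be the Fermat sextic surface. It is simply connected, and $K_B=\cO_B(2)$. It has a plane section consisting of six lines. Their intersection matrix has $-4$ on the diagonal and $1$ elsewhere, so it is nonsingular. The N\'eron--Severi group is primitive in $H^2(B,\Z)$. Hence there are six line bundles whose classes are part of a basis of $H^2(B,\Z)$. Let $Y\to B$ be the associated principal bundle with group $(\C^*)^6=\C^6/\Z^6$. The boundary map $\pi_2(B)\to\Z^6$ is onto, so $Y$ is simply connected.

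Divide each fiber $Y_b$ by $W_b$. We get a compact complex fivefold $\pi:X\to B$, locally isomorphic over $B$ to $\mathcal U/\Z^6$. The fiber bundle $Y\to X$ has fibers $\C^3$, so $X$ is simply connected. Moreover, $K_X=\pi^*(K_B\otimes\det\mathcal U^*)$ is trivial.

Cover $B$ by finitely many coordinate balls $O$, each relatively compact in a larger one over which $Y$ and $\mathcal U$ are trivial. Then $\pi^{-1}(O)$ is the quotient of $O\times\C^3$ by six translations $(b,v)\mapsto(b,v+s_j(b))$. Let $\mathcal F_O$ be the space of functions spanned by $1$, the coordinates of $b$ and $v$, and the components of the $s_j$. It is finite dimensional, and $\Z^6$ acts on it unipotently. Choose $k\geq2$ such that, for every $O$, no nonzero element of $\mathcal F_O$ has zero $(k-1)$-jet at any point. This is possible because the elements involving $v$ have nowhere vanishing differential, while the others form a finite dimensional space of functions holomorphic near $\overline O$.

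Let $\Lambda$ be the exterior algebra of the jet bundle $J^k(\cO_X)$. The exterior product of the $k$-jets of a basis of $\mathcal F_O$ is $\Z^6$-invariant. It defines a nowhere vanishing section $w_O$ of $\Lambda$ over $\pi^{-1}(O)$. By Grauert's theorem $\pi_*\Lambda$ is coherent, so $\pi_*\Lambda\otimes K_B^m$ is globally generated for some $m\geq1$. Regard $\pi^*K_B^m$ as a subbundle of $(\Omega^2_X)^{\otimes m}$, and let $\phi$ consist of bases of
$$
H^0(X,\pi^*K_B^m)\qquad\text{and}\qquad H^0(X,\Lambda\otimes\pi^*K_B^m).
$$
This is a geometric structure of affine type and order $k$. Since $K_B^m$ is very ample, the local automorphisms of $\phi$ preserve each fiber of $\pi$. So $\phi$ is not locally homogeneous.

Consider a $k$-jet of biholomorphism at $x\in\pi^{-1}(O)$ of the form ${\rm Id}+\zeta$, with $\zeta\in{\rm S}^kT_x^*X\otimes T_xX$, which fixes the value of $\phi$ at $x$. It acts trivially on $\Omega^2_{X,x}$. By global generation it fixes $w_O(x)$, so it preserves the space of $k$-jets of elements of $\mathcal F_O$. It changes the jet of $u\in\mathcal F_O$ by $du\circ\zeta$, whose $(k-1)$-jet is zero. By the choice of $k$, we get $du\circ\zeta=0$ for all $u\in\mathcal F_O$. As $\mathcal F_O$ contains a coordinate system, $\zeta=0$.

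Finally, let ${\rm Id}+\zeta$, with $\zeta\in{\rm S}^{k+l}T_x^*X\otimes T_xX$, preserve the $l$-jet of $\phi$ at $x$. Then every $l$-th partial derivative of $\zeta$ fixes the value of $\phi$ at $x$ in the above sense, so $\zeta=0$. Thus $\phi$ is rigid.
\end{proof}

\begin{thebibliography}{ZZZZZ}

\bibitem[At]{At} M. F. Atiyah, Complex analytic connections in fibre bundles, \textit{Trans. Amer. Math. Soc.} \textbf{85} (1957), 181--207.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, \textit{J. Amer. Math. Soc.} \textbf{23} (2010), 405--468.

\bibitem[BCDG]{BCDG} I. Biswas, J. Cao, S. Dumitrescu and H. Guenancia, Geometry of $K$-trivial Moishezon manifolds: decomposition theorem and holomorphic geometric structures, arXiv:2306.16729.

\bibitem[BD1]{BD1} I. Biswas and S. Dumitrescu, Holomorphic affine connections on non-K\"ahler manifolds, \textit{Internat. J. Math.} \textbf{27} (2016), arXiv:1602.04677.

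\bibitem[BD2]{BD2} I. Biswas and S. Dumitrescu, Holomorphic Riemannian metric and the fundamental group, arXiv:1804.03014.

\bibitem[BD3]{BD3} I. Biswas and S. Dumitrescu, Non-K\"ahler Calabi--Yau manifolds and holomorphic geometric structures, arXiv:2511.10139.

\bibitem[BDM]{BDM} I. Biswas, S. Dumitrescu and B. McKay, Cartan geometries on complex manifolds of algebraic dimension zero, arXiv:1804.08949.

\bibitem[Bl]{Bl} A. Blanchard, Sur les vari\'et\'es analytiques complexes, \textit{Ann. Sci. \'Ecole Norm. Sup.} \textbf{73} (1956), 157--202.

\bibitem[Ca]{Ca} F. Campana, Orbifolds, special varieties and classification theory, \textit{Ann. Inst. Fourier} \textbf{54} (2004), 499--630.

\bibitem[CP]{CP} F. Campana and M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, \textit{Publ. Math. IH\'ES} \textbf{129} (2019), 1--49, arXiv:1508.02456.

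\bibitem[Du]{Du} S. Dumitrescu, Meromorphic almost rigid geometric structures, in \textit{Geometry, Rigidity, and Group Actions}, Chicago Lectures in Mathematics, 32--58, arXiv:0805.4506.

\bibitem[DM]{DM} S. Dumitrescu and B. McKay, Affine connections on complex manifolds of algebraic dimension zero, arXiv:1508.00373.

\bibitem[En]{En} I. Enoki, Stability and negativity for tangent sheaves of minimal K\"ahler spaces, in \textit{Geometry and Analysis on Manifolds}, Lecture Notes in Math. \textbf{1339}, Springer, 1988, 118--126.

\bibitem[Ep]{Ep} D. B. A. Epstein, Foliations with all leaves compact, \textit{Ann. Inst. Fourier} \textbf{26} (1976), 265--282.

\bibitem[Gr]{Gr} M. Gromov, Rigid transformations groups, in \textit{G\'eom\'etrie diff\'erentielle}, Travaux en Cours \textbf{33}, Hermann, 1988, 65--139.

\bibitem[Gu]{Gu} H. Guenancia, Semistability of the tangent sheaf of singular varieties, \textit{Algebr. Geom.} \textbf{3} (2016), 508--542.

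\bibitem[GT]{GT} H. Guenancia and B. Taji, Orbifold stability and Miyaoka--Yau inequality for minimal pairs, \textit{Geom. Topol.} \textbf{26} (2022), 1435--1482, arXiv:1611.05981.

\bibitem[Hi]{Hi} H. Hironaka, Flattening theorem in complex-analytic geometry, \textit{Amer. J. Math.} \textbf{97} (1975), 503--547.

\bibitem[IKO]{IKO} M. Inoue, S. Kobayashi and T. Ochiai, Holomorphic affine connections on compact complex surfaces, \textit{J. Fac. Sci. Univ. Tokyo} \textbf{27} (1980), 247--264.

\bibitem[KMM]{KMM} Y. Kawamata, K. Matsuda and K. Matsuki, Introduction to the minimal model problem, \textit{Adv. Stud. Pure Math.} \textbf{10} (1987), 283--360.

\bibitem[No]{No} K. Nomizu, On local and global existence of Killing vector fields, \textit{Ann. of Math.} \textbf{72} (1960), 105--120.

\bibitem[Ro]{Ro} M. Rosenlicht, A remark on quotient spaces, \textit{An. Acad. Brasil. Ci.} \textbf{35} (1963), 487--489.

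\bibitem[Si1]{Si1} C. T. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, \textit{J. Amer. Math. Soc.} \textbf{1} (1988), 867--918.

\bibitem[Si2]{Si2} C. T. Simpson, Higgs bundles and local systems, \textit{Publ. Math. IH\'ES} \textbf{75} (1992), 5--95.

\bibitem[Ya]{Ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation. I, \textit{Comm. Pure Appl. Math.} \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
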